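\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\cch}{cch}
\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\codim}{codim}

\title{\bfseries Optimal circular list coloring of planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$(k,q)$-coloring} of a graph assigns elements of $\Z_k$ to its vertices so that adjacent vertices are at cyclic distance at least $q$. The \emph{circular choosability} is the infimum of the numbers $t$ for which such a coloring can always be chosen from lists of size at least $tq$. Mohar asked for its supremum over planar graphs, and Havet, Kang, M\"uller, and Sereni proved that the answer lies between $6$ and $8$. We show that it is $6$. More generally, the circular choosability of any graph with an edge is at most twice its fractional arboricity, and its supremum over planar graphs of girth at least $g$ is
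\[
\frac{2g}{g-2}
\]
for every $g\ge3$. We also determine asymptotically the Steinberg-type threshold of Hu and Li for homomorphisms to cycles of prime length, and disprove their conjectured bound for it.
\end{abstract}

\section{Introduction}

Graphs in this paper are finite and have no loops; only multigraphs may have parallel edges. For a vertex set $S$ of a multigraph $G$, we write $e_G(S)$, or simply $e(S)$, for the number of edges with both ends in $S$. The \emph{maximum average degree} and the \emph{fractional arboricity} of $G$ are
\[
\mad(G)=\max_{|S|\ge1}\frac{2e(S)}{|S|}
\qquad\text{and}\qquad
\Upsilon(G)=\max_{|S|\ge2}\frac{e(S)}{|S|-1}.
\]

Let $k\ge2q$ be positive integers. A \emph{$(k,q)$-coloring} of $G$ is a map $\phi\colon V(G)\to\{0,\ldots,k-1\}$ with $q\le|\phi(u)-\phi(v)|\le k-q$ for every edge $uv$. The infimum of $k/q$ over such colorings is the circular chromatic number $\chi_c(G)$ of Vince~\cite{Vince}. Its list version is due to Mohar~\cite{Mohar} and Zhu~\cite{Zhu}. Call $G$ \emph{circularly $t$-choosable} if, for all $k,q$ and all lists $L(v)\subseteq\{0,\ldots,k-1\}$ of size at least $tq$, there is a $(k,q)$-coloring with $\phi(v)\in L(v)$ for every $v$. The \emph{circular choosability} $\cch(G)$ is the infimum of such $t$.

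Zhu~\cite{Zhu} proved that $\cch(G)\le\Delta(G)+1$, and that $\cch(G)\le2d$ when $G$ is $d$-degenerate. Norine~\cite{Norine} brought the polynomial method into the subject to determine the circular choosability of even cycles. Norine, Wong, and Zhu~\cite{NWZ} then showed that $\cch(G)\le\mad(G)$ for every connected bipartite graph $G$ that is not a tree.

For ordinary list coloring of planar graphs, the optimal list size is five, by theorems of Thomassen~\cite{Thomassen} and Voigt~\cite{Voigt}. In 2003, Mohar asked the corresponding circular question. Let $\tau(g)$ be the supremum of $\cch(G)$ over planar graphs $G$ of girth at least $g$.

\begin{problem}[Mohar~\cite{Mohar}]\label{prob:mohar}
What is the best upper bound $\tau(3)$ on the circular choosability of planar graphs?
\end{problem}

Havet, Kang, M\"uller, and Sereni~\cite{HKMS} proved that $6\le\tau(3)\le8$. They also showed that $\tau(g)\ge2g/(g-2)$ for all $g$, and gave larger upper bounds. To our knowledge, none of the values $\tau(g)$ has been determined. Without lists, there has been recent progress. Building on work of Jafari and on a lattice method of Alon, Buci\'c, and Davies, Naserasr~\cite{Naserasr} proved that planar graphs of odd girth at least $g$ satisfy $\chi_c<2g/(g-2)$.

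We solve Problem~\ref{prob:mohar}, and its analogue for each girth, by means of a bound that holds for all graphs.

\begin{theorem}\label{thm:general}
Every graph $G$ with at least one edge satisfies
\[
\cch(G)\le2\Upsilon(G)\le\mad(G)+1.
\]
\end{theorem}

\begin{theorem}\label{thm:planar}
Let $g\ge3$ be an integer. If $G$ is a planar graph of girth at least $g$, then
\[
\cch(G)<\frac{2g}{g-2}.
\]
Moreover, $\tau(g)=2g/(g-2)$. In particular, every planar graph is circularly $6$-choosable, and $6$ cannot be replaced by a smaller number.
\end{theorem}

Our method also applies to a Steinberg-type question of Hu and Li~\cite{HuLi}. For an odd prime $p$, let $f(p)$ be the least integer such that every planar graph of girth $p$ with no cycle of length from $p+1$ to $f(p)$ has a homomorphism to the cycle $C_p$. For $p\ge5$, they proved that $p^2-\frac52p+\frac32\le f(p)\le2p^2+O(p)$, and they proposed the following.

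\begin{conjecture}[Hu--Li~\cite{HuLi}]\label{conj:huli}
Every prime $p\ge5$ satisfies $f(p)\le p(p-2)$.
\end{conjecture}

We show that this fails for every such prime, although its leading term is correct. The exact value of $f(p)$ remains open.

\begin{theorem}\label{thm:steinberg}
Every prime $p\ge5$ satisfies $f(p)\ge(p-1)^2$. Moreover, $f(p)=(1+o(1))p^2$ as $p\to\infty$.
\end{theorem}

Our first extension lemma resembles an idea used by Liu, Sun, and Wang~\cite{LSW} to color $\{\mathrm{cap},\mathrm{even\ hole}\}$-free graphs. In a clique blowup of a path, they record the slack left by consecutive bags, and extend prescribed end colors whenever the total slack is large enough. They then choose the colors of one bag so that two holes can be completed at once. Our lemma concerns arbitrarily many cycles. If each edge forbids some differences in $\Z_p$, then slightly more than $p$ units of slack per independent cycle, in every subgraph, are enough (Lemma~\ref{lem:slack}).

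The proof of this statement needs different tools from those of~\cite{LSW}. We combine the polynomial method with the comparison between $F$-pure thresholds and log canonical thresholds. The spanning-tree correction theorem in~\cite{Naserasr} has a hypothesis dual to ours, but there the permitted values form intervals. Lists require arbitrary sets.

Section~\ref{sec:prelim} states the results that we quote and derives a nonvanishing property of graph polynomials. Section~\ref{sec:extension} contains the two extension lemmas. Theorems~\ref{thm:general} and~\ref{thm:planar} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:steinberg} in Section~\ref{sec:steinberg}.

\section{Preliminaries}\label{sec:prelim}

We begin with the form of the Combinatorial Nullstellensatz that will turn a nonzero coefficient into a coloring.

\begin{lemma}[Alon~\cite{Alon}]\label{lem:alon}
Let $p$ be a prime and let $h\in\F_p[x_1,\ldots,x_n]$. Suppose that some monomial of degree $\deg h$ has a nonzero coefficient in $h$ and has all exponents at most $p-1$. Then $h$ is nonzero at some point of $\F_p^n$.
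\end{lemma}

To find such a monomial, we use two invariants of a nonzero polynomial $h\in\Z[x_1,\ldots,x_n]$ with $h(0)=0$. Its \emph{log canonical threshold} $\lct(h)$ is the supremum of the numbers $c>0$ for which $|h|^{-2c}$ is integrable near the origin of $\mathbb C^n$. For a prime $p$ modulo which $h$ is nonzero, let $\nu_h(p^j)$ be the largest integer $r$ such that
\[
h^r\notin\bigl(x_1^{p^j},\ldots,x_n^{p^j}\bigr)
\quad\text{in }\F_p[x_1,\ldots,x_n].
\]
The limit $\fpt_p(h)=\lim_{j\to\infty}\nu_h(p^j)/p^j$ exists and is called the \emph{$F$-pure threshold} of $h$ at the origin. The next result follows from the work of Hara and Yoshida~\cite{HY}; it is stated in this form in~\cite[Theorem~3.4]{MTW}.

\begin{lemma}[Hara--Yoshida~\cite{HY}; Musta\c t\u a--Takagi--Watanabe~\cite{MTW}]\label{lem:limit}
For every nonzero $h\in\Z[x_1,\ldots,x_n]$ with $h(0)=0$, we have $\fpt_p(h)\to\lct(h)$ as the prime $p$ tends to infinity.
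\end{lemma}

For a product of linear forms, the limit is known explicitly. Musta\c t\u a treated the case without repeated factors, and Teitler the general case.

\begin{lemma}[Musta\c t\u a~\cite{Mustata}; Teitler~\cite{Teitler}]\label{lem:arrangement}
Let $h=\ell_1^{a_1}\cdots\ell_m^{a_m}$, where the $\ell_i$ are nonzero, pairwise nonproportional linear forms on $\mathbb C^n$ and the $a_i$ are positive integers. Then
\[
\lct(h)=\min_W\frac{\codim W}{\sum_{i\colon W\subseteq\ker\ell_i}a_i},
\]
where $W$ ranges over the intersections of nonempty families of the hyperplanes $\ker\ell_i$.
\end{lemma}

For a multigraph $H$, let $P_H=\prod_{uv\in E(H)}(x_u-x_v)$. This polynomial is defined up to sign, and parallel edges give repeated factors. Both extension lemmas rest on the following corollary.

\begin{corollary}\label{cor:nonzero}
For every $n$ and $0<\varepsilon<1$, there is a number $p_0(n,\varepsilon)$ with the following property. Let $p\ge p_0(n,\varepsilon)$ be prime, and let $H$ be a multigraph with at most $n$ vertices such that
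\[
e_H(S)\le(1-\varepsilon)p(|S|-1)
\]
for every nonempty $S\subseteq V(H)$. Then, over $\F_p$, the polynomial $P_H$ does not belong to the ideal $(x_v^p\colon v\in V(H))$.
\end{corollary}

\begin{proof}
We may assume that $V(H)=\{1,\ldots,n\}$ and that $H$ has an edge. Fix an integer $M\ge n^2/\varepsilon$. Let $m_{ij}$ be the number of edges between $i$ and $j$, and put
\[
a_{ij}=\lceil Mm_{ij}/p\rceil,
\qquad
h=\prod_{i<j}(x_i-x_j)^{a_{ij}}.
\]
Since $m_{ij}<p$, we have $a_{ij}\le M$. Thus $h$ belongs to a finite set of integer polynomials that depends only on $n$ and $\varepsilon$. For $|S|\ge2$,
\begin{equation}\label{eq:rounded}
\sum_{\{i,j\}\subseteq S}a_{ij}
\le M(1-\varepsilon)(|S|-1)+\binom n2
\le M(1-\varepsilon/2)(|S|-1).
\end{equation}

An intersection $W$ of hyperplanes $x_i=x_j$ consists of the vectors that are constant on the parts of some partition $S_1,\ldots,S_c$ of $V(H)$. Its codimension is $\sum_t(|S_t|-1)$, and it lies in the hyperplane $x_i=x_j$ exactly when $i$ and $j$ are in the same part. Summing~\eqref{eq:rounded} over the parts and applying Lemma~\ref{lem:arrangement}, we obtain
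\[
\lct(h)\ge\frac1{M(1-\varepsilon/2)}>\frac1M.
\]

Now $h^{\nu_h(p)+1}\in(x_1^p,\ldots,x_n^p)$ over $\F_p$. Raising this relation to the power $p^{j-1}$ gives $\nu_h(p^j)<p^{j-1}(\nu_h(p)+1)$. Hence $\nu_h(p)\ge p\fpt_p(h)-1$. Apply Lemma~\ref{lem:limit} to each of the finitely many possible polynomials $h$. It follows that $\nu_h(p)\ge\lceil p/M\rceil$ once $p$ is large in terms of $n$ and $\varepsilon$. Thus $h^{\lceil p/M\rceil}\notin(x_1^p,\ldots,x_n^p)$. Since $a_{ij}\lceil p/M\rceil\ge m_{ij}$, the polynomial $P_H$ divides $h^{\lceil p/M\rceil}$, and so it also lies outside this ideal.
\end{proof}

The planar separator theorem is needed only for Theorem~\ref{thm:steinberg}.

\begin{lemma}[Lipton--Tarjan~\cite{LT}]\label{lem:separator}
The vertices of a $t$-vertex planar graph can be partitioned into sets $A,B,C$ such that $|A|,|B|\le2t/3$, $|C|\le\sqrt{8t}$, and no edge joins $A$ to $B$.
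\end{lemma}

We shall use it to pass from a dense planar multigraph to a dense part of bounded order.

\begin{corollary}\label{cor:small}
For every $\eta>0$, there is an integer $N$ with the following property. If $p>0$ and $D$ is a nonempty planar multigraph with at least $(1+2\eta)p|V(D)|$ edges, then some $R\subseteq V(D)$ satisfies $2\le|R|\le N$ and $e(R)\ge(1+\eta)p|R|$.
\end{corollary}

\begin{proof}
Put $\psi(t)=(1+2\eta)(t-8\sqrt t)$. Choose an integer $N_0\ge100$ such that $\psi(t)\ge(1+\eta)t$ for all $t\ge N_0$, and let $N=3N_0$. If $|V(D)|\le N$, take $R=V(D)$. Otherwise, take a smallest set $R$ with $|R|\ge N_0$ and $e(R)\ge p\psi(|R|)$. It suffices to show that $t=|R|$ is at most $N$.

Suppose that $t>N$, and apply Lemma~\ref{lem:separator} to $D[R]$. The numbers $t_1=|A\cup C|$ and $t_2=|B\cup C|$ satisfy $t/3\le t_i<t$ and $t\le t_1+t_2\le t+3\sqrt t$. Hence
\[
\sqrt{t_1}+\sqrt{t_2}\ge\bigl(\sqrt{1/3}+\sqrt{2/3}\bigr)\sqrt t>\tfrac{11}{8}\sqrt t,
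\]
which gives $\psi(t_1)+\psi(t_2)\le\psi(t)$. As $e(R)\le e(A\cup C)+e(B\cup C)$, one of $A\cup C$ and $B\cup C$ contradicts the choice of $R$.
\end{proof}

\section{Extending a coloring through many cycles}\label{sec:extension}

In the first lemma, each edge has a fixed direction and forbids an arbitrary set of color differences.

\begin{lemma}\label{lem:slack}
Let $H$ be a graph with at most $n$ vertices, let $0<\varepsilon<1$, and let $p\ge p_0(n,\varepsilon)$ be prime. For each edge $uv$, directed from $u$ to $v$, let $F_{uv}\subseteq\Z_p$. Suppose that
\begin{equation}\label{eq:slack}
\sum_{uv\in E(H[S])}|F_{uv}|\le(1-\varepsilon)p(|S|-1)
\end{equation}
for every nonempty $S\subseteq V(H)$. Then any color prescribed at one vertex extends to a map $\phi\colon V(H)\to\Z_p$ with $\phi(u)-\phi(v)\notin F_{uv}$ for every edge $uv$.
\end{lemma}

\begin{proof}
Let $H'$ be obtained by replacing each edge $uv$ with $|F_{uv}|$ parallel edges. The homogeneous part of highest degree of
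\[
h=\prod_{uv\in E(H)}\ \prod_{c\in F_{uv}}(x_u-x_v-c)
\]
is $\pm P_{H'}$. By~\eqref{eq:slack} and Corollary~\ref{cor:nonzero}, this part contains a monomial with all exponents at most $p-1$. Lemma~\ref{lem:alon} gives a point $\phi$ with $h(\phi)\ne0$. Adding a constant to $\phi$ produces the prescribed color.
\end{proof}

Call $p-|F_{uv}|$ the \emph{slack} of $uv$. Condition~\eqref{eq:slack} says that the total slack in $H[S]$ is at least
\[
p\bigl(e(S)-|S|+1\bigr)+\varepsilon p(|S|-1).
\]
When $H[S]$ is connected, the first term is $p$ times its number of independent cycles. For one cycle, the lemma is an approximate form of the Cauchy--Davenport theorem. For two cycles sharing an edge, it plays the role of the two-hole lemma of~\cite{LSW}.

The second lemma is a dual version, used only in Section~\ref{sec:steinberg}. There its vertices will be faces, and each edge will provide one unit of slack. The group-ring step in its proof is standard; see~\cite{ALM}.

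\begin{lemma}\label{lem:dual}
Fix $N$ and $0<\eta<1$, and let $p$ be a sufficiently large prime. Let $D$ be a multigraph on a set $R$ with $2\le|R|\le N$. Suppose that $R$ is the only set $S\subseteq R$ with $|S|\ge2$ and $e(S)\ge(1+\eta)p(|S|-1)$. For each edge $e=uv$, let $b_e=d_e(\mathbf 1_u-\mathbf 1_v)\in\Z_p^R$, where $d_e\ne0$. Then every vector in $\Z_p^R$ with coordinate sum zero equals $\sum_{e\in Z}b_e$ for some $Z\subseteq E(D)$.
\end{lemma}

\begin{proof}
Put $r=|R|-1$. After deleting edges, we may assume that $e(R)=\lceil(1+\eta)pr\rceil$. Let $m_{uv}$ be the number of edges between $u$ and $v$. The two sides of any cut together contain at most $(1+\eta)p(r-1)$ edges, so the cut has at least $p$ edges. Hence the pairs with $m_{uv}\ge p/N^2$ contain a spanning tree, with edges $u_1v_1,\ldots,u_rv_r$. Put $y_i=x_{u_i}-x_{v_i}$. Every difference $x_u-x_v$ is a linear combination of the independent forms $y_1,\ldots,y_r$.

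\begin{claim}\label{claim:top}
There is a spanning submultigraph $K$ of $D$ with $r(p-1)$ edges such that $(y_1\cdots y_r)^{p-1}$ has a nonzero coefficient in $P_K$ over $\F_p$.
\end{claim}

\noindent\textbf{Proof of Claim~\ref{claim:top}.}
Let $\delta=\eta/(4N^3)$. Form $H$ by keeping $\lfloor(1-\delta)m_{uv}/(1+\eta)\rfloor$ edges between each pair $u,v$. For large $p$, we have $e_H(S)\le(1-\delta/2)p(|S|-1)$ for all nonempty $S$, and $e_H(R)\ge(1-\delta)pr-N^2$. Since $y_i^p=x_{u_i}^p-x_{v_i}^p$, Corollary~\ref{cor:nonzero} shows that $P_H$, written in the variables $y_i$, contains a monomial $\prod_i y_i^{a_i}$ with all $a_i\le p-1$. For large $p$,
\[
\sum_i(p-1-a_i)=r(p-1)-e_H(R)\le\delta pN+N^2\le\frac{\eta p}{2N^2}.
\]
At least $\eta m_{u_iv_i}/2\ge\eta p/(2N^2)$ edges between $u_i$ and $v_i$ are not in $H$. Adding $p-1-a_i$ of them for each $i$ gives $K$.\hfill$\Box$

\medskip
Let $\Gamma$ be the group of vectors with coordinate sum zero. It has the basis $\gamma_i=\mathbf 1_{u_i}-\mathbf 1_{v_i}$. Write $X^\gamma$ for the element of the group ring $\F_p[\Gamma]$ corresponding to $\gamma$. Setting $X^{\gamma_i}=1+y_i$ identifies this ring with $\F_p[y_1,\ldots,y_r]/(y_1^p,\ldots,y_r^p)$. For $e=uv$, the element $X^{b_e}-1$ equals $d_e(x_u-x_v)$ plus terms of degree at least two. The only nonzero monomial of degree at least $r(p-1)$ in this ring is $(y_1\cdots y_r)^{p-1}$. By Claim~\ref{claim:top}, there is therefore a constant $c\ne0$ such that
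\[
\prod_{e\in E(K)}(X^{b_e}-1)
=c\prod_{i=1}^r(X^{\gamma_i}-1)^{p-1}
=c\sum_{\gamma\in\Gamma}X^\gamma.
\]
Every $X^\gamma$ must thus occur when the left side is expanded, which proves Lemma~\ref{lem:dual}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:general} and~\ref{thm:planar}}\label{sec:main}

We prove a stronger statement, with separate conditions on the number of colors and on the sizes of the lists. The prime in its proof is auxiliary, so the size of $p_0$ causes no loss.

\begin{lemma}\label{lem:lists}
Let $G$ be a graph with at least one edge, and let $k,q$ be positive integers with $k/q>2\Upsilon(G)$. If $L(v)\subseteq\{0,\ldots,k-1\}$ and $|L(v)|>q\mad(G)$ for every $v$, then $G$ has a $(k,q)$-coloring from these lists.
\end{lemma}

\begin{proof}
For nonempty $S\subseteq V(G)$, put
\[
A(S)=\frac{2q}{k}\,e(S),
\qquad
B(S)=A(S)+\sum_{v\in S}\frac{k-|L(v)|}{k}.
\]
The hypothesis on $k/q$ gives $A(S)<|S|-1$ when $|S|\ge2$. The hypothesis on the lists gives $2q\,e(S)<\sum_{v\in S}|L(v)|$, and so $B(S)<|S|$. There are finitely many sets $S$, so we can fix $0<\varepsilon<1/2$ with
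\[
A(S)\le(1-2\varepsilon)(|S|-1)
\quad\text{and}\quad
B(S)\le(1-2\varepsilon)|S|
\]
for all of them. Choose a prime $p\ge p_0(|V(G)|+1,\varepsilon)$ with $\varepsilon p\ge|E(G)|+k|V(G)|$.

Identify $\Z_p$ with $\{0,\ldots,p-1\}$. Put $Q=\lceil qp/k\rceil$, and define $\rho\colon\Z_p\to\{0,\ldots,k-1\}$ by $\rho(y)=\lfloor ky/p\rfloor$. Each fiber of $\rho$ has at most $p/k+1$ elements. Let $H$ be obtained from $G$ by adding a vertex $z$ adjacent to all other vertices. For $uv\in E(G)$ and $v\in V(G)$, respectively, set
\[
F_{uv}=\{-(Q-1),\ldots,Q-1\}\bmod p,
\qquad
F_{vz}=\{y\in\Z_p\colon\rho(y)\notin L(v)\}.
\]
Then
\[
|F_{uv}|\le\frac{2q}{k}\,p+1,
\qquad
|F_{vz}|\le\frac{k-|L(v)|}{k}\,p+k.
\]
If $S\subseteq V(G)$ and $|S|\ge2$, the forbidden sets in $H[S]$ have total size at most
\[
pA(S)+\varepsilon p\le(1-\varepsilon)p(|S|-1).
\]
If $S\subseteq V(G)$ is nonempty, those in $H[S\cup\{z\}]$ have total size at most
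\[
pB(S)+\varepsilon p\le(1-\varepsilon)p|S|.
\]
Thus~\eqref{eq:slack} holds. Let $\phi$ be given by Lemma~\ref{lem:slack}, with $\phi(z)=0$.

The edges at $z$ ensure that $\rho(\phi(v))\in L(v)$ for every $v\in V(G)$. Consider an edge $uv$ of $G$, named so that $\phi(u)\ge\phi(v)$. Then $Q\le\phi(u)-\phi(v)\le p-Q$, and hence
\[
q\le\frac{k\phi(u)}p-\frac{k\phi(v)}p\le k-q.
\]
Both bounds are integers, so they remain valid when the two fractions are rounded down. Therefore $\rho\circ\phi$ is the required coloring.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $t>2\Upsilon(G)$, and consider lists of size at least $tq$ in $\{0,\ldots,k-1\}$. Then $k/q\ge t>2\Upsilon(G)\ge\mad(G)$, so Lemma~\ref{lem:lists} applies. Hence $\cch(G)\le2\Upsilon(G)$. For the second inequality, every $S$ with $|S|\ge2$ satisfies
\[
\frac{2e(S)}{|S|-1}=\frac{2e(S)}{|S|}+\frac{2e(S)}{|S|(|S|-1)}\le\mad(G)+1.\qedhere
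\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Let $G$ be planar with girth at least $g$; we may assume that it has an edge. If $G[S]$ is a forest, then $e(S)\le|S|-1$. Otherwise, Euler's formula gives $e(S)\le g(|S|-2)/(g-2)$. Thus $\Upsilon(G)<g/(g-2)$, and the upper bound follows from Theorem~\ref{thm:general}.

The matching lower bound is due to Havet, Kang, M\"uller, and Sereni~\cite{HKMS}. We include a proof for completeness. Fix an integer $q\ge g$, and put
\[
\sigma=\left\lfloor\frac{4q-3}{g-2}\right\rfloor,\qquad
T=2q+\sigma,\qquad
\theta=4q-2-(g-2)\sigma\ge1,\qquad
n=\left\lceil\frac{2q}{\theta}\right\rceil.
\]
Let $a=\lfloor(g-1)/2\rfloor$ and $b=\lceil(g-1)/2\rceil$. Take two vertices $u,v$, called \emph{hubs}, and a path $x_1\ldots x_n$. Join each $x_i$ to $u$ and to $v$ by new paths, called \emph{legs}. Their lengths are $a$ and $b$, respectively, when $i$ is odd, and $b$ and $a$ when $i$ is even. Let $G$ consist of $T^2$ copies of this graph that share only the hubs.

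The graph $G$ is planar, and $G-\{u,v\}$ is a forest. A cycle through exactly one hub has length at least $\min\{a+b+1,2a+2\}\ge g$. Every path between the hubs has length at least $\min\{a+b,2a+1\}\ge g-1$. Hence $G$ has girth at least $g$.

Direct every leg away from its hub, and direct each path $x_1\ldots x_n$ towards $x_n$. Set $j(u)=j(v)=1$, and define recursively
\[
j(w)=T-\sum_{w'\to w}\bigl(2q-j(w')\bigr)
\]
for the other vertices. An internal vertex of a leg at distance $h$ from its hub has $j(w)=1+h\sigma\le2q-1$, because $h\le(g-2)/2$. It follows that $j(x_1)=2q-\theta$, and then that $j(x_i)=2q-i\theta$. Consequently $j(x_n)\le0$, whereas $1\le j(w)\le2q-1$ for all vertices other than the copies of $x_n$.

Choose $k$ large. In $\Z_k$, take intervals $L(u)$ and $L(v)$ of size $T$, and an interval $J(w)$ of size $j(w)$ for each vertex $w$ other than the hubs and the copies of $x_n$. Place all these intervals at pairwise distance at least $2q$. Index the copies by the pairs $(\alpha,\beta)\in L(u)\times L(v)$. Within the copy $(\alpha,\beta)$, put $J(u)=\{\alpha\}$, $J(v)=\{\beta\}$, and $J(x_n)=\varnothing$. For an interval $J$ with $1\le|J|\le2q-1$, let $J^*$ be the set of the $2q-|J|$ colors that are within distance $q-1$ of every member of $J$. Give each vertex $w$ other than the hubs the list
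\[
L(w)=J(w)\cup\bigcup_{w'\to w}J(w')^*.
\]
This union is disjoint, so $|L(w)|\ge T$.

Suppose that $\phi$ is a $(k,q)$-coloring from these lists, and consider the copy indexed by $(\phi(u),\phi(v))$. If $w'\to w$ and $\phi(w')\in J(w')$, then $\phi(w)\notin J(w')^*$. By induction, $\phi(w)\in J(w)$ throughout this copy, which is impossible at $x_n$. Hence $\cch(G)\ge T/q$. Letting $q$ tend to infinity gives $\tau(g)\ge2+4/(g-2)=2g/(g-2)$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:steinberg}}\label{sec:steinberg}

We regard $C_p$ as the graph on $\Z_p$ in which adjacent elements differ by $\pm1$. A sum of $p$ terms $\pm1$ is divisible by $p$ only if all its terms are equal. Thus every homomorphism from a $p$-cycle to $C_p$ is an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:steinberg}]
For the lower bound, we modify the construction of Hu and Li~\cite{HuLi}, which is based on a wheel of DeVos. Put $d=(p-1)/2$. Take a cycle, called the \emph{rim}, of odd length $(p-1)^2+1$. Extend each rim edge $e$ to a $p$-cycle by a new path of length $p-1$, and let $y_e$ be the middle vertex of this path. Join a new vertex $z$ to each $y_e$ by a \emph{chain}. This is a path of length $p-2$ in which every edge is replaced by a $p$-cycle, with the two ends of the edge at distance $d$ on that cycle. The resulting graph is planar.

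Consider a cycle other than these $p$-cycles. If it avoids $z$, then it is at least as long as the rim. Otherwise, it traverses two whole chains, and uses at least $d$ further edges beyond each of them. Its length is then at least $2(p-2)d+2d=(p-1)^2$. Hence the graph has girth $p$ and no cycle of length from $p+1$ to $p(p-2)$.

Suppose that $\phi$ is a homomorphism to $C_p$, with $\phi(z)=0$. Each cycle of a chain changes the color by $\pm d$. Thus $\phi(y_e)=md$ for some odd $m$ with $|m|\le p-2$, and so $\phi(y_e)\ne0$. On the other hand, the rim is odd, so its image contains every edge of $C_p$. If $e$ is mapped to the edge $\{d,d+1\}$, then the $p$-cycle through $e$ forces $\phi(y_e)=0$. This contradiction shows that $f(p)\ge(p-1)^2$.

For the upper bound, fix $0<\varepsilon<1$, and let $p$ be a sufficiently large prime. We show that a plane graph maps to $C_p$ if all its cycles of length at most $(1+\varepsilon)p^2$ have length exactly $p$. Let $G$ be a counterexample with $|V(G)|+|E(G)|$ minimum. Then $G$ is connected.

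Distinct $p$-cycles of $G$ are edge-disjoint. Otherwise, their symmetric difference would have a positive even number of edges, fewer than $2p$, and would decompose into $p$-cycles. Also, every $p$-cycle bounds a face. Otherwise, its two closed sides could be colored by minimality, and the two colorings could be matched by an automorphism of $C_p$.

A \emph{cell} is a $p$-cycle, or an edge lying in no $p$-cycle. Let $I$ be the bipartite incidence graph between the vertices and the cells of $G$. By the preceding paragraph, $I$ is planar; fix an embedding.

\begin{claim}\label{claim:girth}
Every cycle of $I$ has length greater than $4(1+\varepsilon)p$.
\end{claim}

\noindent\textbf{Proof of Claim~\ref{claim:girth}.}
Take a cycle of $I$ through $m$ cells. Replace its passage through each cell by a shortest path in that cell. This gives a closed trail in $G$ with at most $(p-1)/2$ edges in each cell. The trail contains a cycle, which cannot be a $p$-cycle. Hence $m(p-1)/2>(1+\varepsilon)p^2$, and so $2m>4(1+\varepsilon)p$.\hfill$\Box$

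\medskip
Number the vertices of each cell $B$ consecutively, obtaining an injection $\pi_B\colon V(B)\to\Z_p$. A \emph{solution} on a subgraph of $I$ assigns a value $\phi(w)\in\Z_p$ to each of its nodes and a sign $s_B\in\{1,-1\}$ to each of its cells, so that
\[
\phi(v)-\phi(B)=s_B\pi_B(v)
\]
on each of its edges $vB$. A solution on $I$ would give a homomorphism from $G$ to $C_p$. We may therefore choose a minimal subgraph $I'$ of $I$ with no solution. It is connected and has an edge. It has no bridge, since the equation on a bridge can be met by adding a constant to $\phi$ on one side. In particular, $I'$ has minimum degree at least two.

Given the signs, assign the value $s_B\pi_B(v)$ to the edge directed from $B$ to $v$, and its negative to the reverse direction. Orient all faces of $I'$ consistently, and let $\partial(F)$ be the sum of the values around the face $F$. These sums add up to zero. Since face boundaries generate all closed walks, the signs belong to a solution exactly when every $\partial(F)$ vanishes.

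A cell $B$ of degree two in $I'$, with neighbors $v$ and $v'$, lies between two distinct faces. Reversing $s_B$ changes their sums by the opposite nonzero amounts $\pm2(\pi_B(v)-\pi_B(v'))$, and affects no other face. Let $D$ be the planar multigraph on the faces of $I'$ with one edge for each such cell.

Put $n=|V(D)|$. Claim~\ref{claim:girth} gives $|E(I')|\ge2(1+\varepsilon)pn$. By Euler's formula, the sum of $\deg(w)-2$ over the nodes of $I'$ is $2n-4$. Thus the cells of degree at least three are incident with fewer than $6n$ edges. Every edge of $I'$ has exactly one end at a cell, and so
\[
|E(D)|\ge(1+\varepsilon)pn-3n\ge(1+\varepsilon/2)pn.
\]
Apply Corollary~\ref{cor:small} with $\eta=\varepsilon/4$. Inside the resulting set, choose a minimal set $R$ with $|R|\ge2$ and $e_D(R)\ge(1+\eta)p(|R|-1)$. Its size is bounded in terms of $\varepsilon$, so Lemma~\ref{lem:dual} applies to $D[R]$.

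Let $\mathcal B$ be the nonempty set of cells corresponding to the edges of $D[R]$. By minimality, $I'-\mathcal B$ has a solution. Keep its signs, and give arbitrary signs to the cells in $\mathcal B$. A face outside $R$ is incident with no member of $\mathcal B$, so its sum is zero. Hence the vector $(\partial(F))_{F\in R}$ has coordinate sum zero. By Lemma~\ref{lem:dual}, reversing the signs of suitable cells in $\mathcal B$ makes this vector zero, while the other faces are unaffected. Then $I'$ has a solution, a contradiction. Thus $f(p)\le(1+\varepsilon)p^2$ for all large primes $p$, and Theorem~\ref{thm:steinberg} follows.
\end{proof}

\end{document}
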